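\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Mx}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\te}{\mathfrak t}
\newcommand{\ma}{\mathfrak m}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathbf e}
\newcommand{\hh}{\mathsf h}
\newcommand{\res}{\mathbin{\llcorner}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
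\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Partial localization in space]{Partial Localization in Space, Curvature Varifolds, and the Helfrich Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero-thickness limit of the Peletier--R\"oger energy for lipid bilayers, in which a perimeter competes with a $p$-Wasserstein distance. In three space dimensions, and for every $1\le p<\infty$, we prove Gamma-convergence to the bending energy $\int(\frac{p+5}{24}H^2-\frac16K)$. The domain of the limit consists of the curvature varifolds of even multiplicity that satisfy an explicit non-crossing condition. For $p=1$ this contains a conjecture of Lussardi, Peletier and R\"oger. The proof also applies in the plane, where it settles the case $p>1$.

In dimensions four and higher we obtain compactness and the lower bound for all sequences of bounded energy, and the Gamma-limit at every measure of bounded density. The upper bound rests on a strong approximation of non-crossing varifolds by smooth embedded hypersurfaces.
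\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$, $1\le p<\infty$ and $M>0$. We are interested in the term of order $\eps^2$, as $\eps\to0$, of the energy
\begin{equation}
\F^p_\eps(u,v):=\eps\int|\nabla u|+\frac1{p\eps^p}\,d_p(u,v)^p\qquad\text{for }(u,v)\in\K_\eps,
\end{equation}
extended by $\infty$ to other pairs. Here $d_p$ is the $p$-Wasserstein distance and
\[
\K_\eps:=\Big\{(u,v)\in BV(\R^n;\{0,\eps^{-1}\})\times L^1(\R^n;\{0,\eps^{-1}\}):\int u=\int v=M,\ uv=0\Big\}.
\]
A flat bilayer of optimal thickness has energy $1+1/p$ per unit mass, and we set
\[
\G^p_\eps:=\eps^{-2}\big(\F^p_\eps-(1+1/p)M\big).
\]

\subsection{Lipid bilayers and earlier work}
This model is due to Peletier and R\"oger \cite{PR}. The functions $u$ and $v$ are the densities of lipid tails and heads. The perimeter accounts for the hydrophobic effect, and the transport term for the bond between head and tail. No surface is prescribed, yet configurations of low energy are expected to form thin closed sheets that resist bending.

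For $n=2$ and $p=1$ this is the content of \cite[Theorem 4.1]{PR}: the Gamma-limit is the elastica energy on systems of closed $W^{2,2}$-curves without transversal crossings. For $p>1$ compactness is observed in \cite[Section 9.7]{PR}, and Gamma-convergence is conjectured there.

For $n=3$ and $p=1$, Lussardi, Peletier and R\"oger \cite{LPR} proved an estimate from below at fixed $\eps$, and constructed recovery sequences for smooth surfaces. They stated compactness and the lim-inf estimate as \cite[Conjecture 2.4]{LPR}. Lussardi and R\"oger \cite{LR} proved these two properties for a simplified energy, defined on surfaces with a globally Lipschitz director field and without a thickness variable. To our knowledge the conjecture itself has remained open; see also the account in \cite{FR}.

\subsection{The main result}
We prove the full Gamma-convergence in $\R^3$, for every $p$:
\[
\G^p_\eps\ \xrightarrow{\ \Gamma\ }\ \int\Big(\frac{p+5}{24}H^2-\frac16K\Big)\,d\mu .
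\]
Here $H$ and $K$ are the sum and the product of the principal curvatures. The limit is finite exactly when $\mu$ has mass $M$ and is twice an integral varifold with second fundamental form in $L^2$ and without crossings. The limit is also the relaxation of the same energy from smooth embedded closed surfaces. This goes beyond the conjecture of \cite{LPR}, which neither identifies the attainable limits nor asserts that the lower bound is sharp at non-smooth ones.

The arguments work in every dimension, with one restriction. For $n\ge4$ we construct recovery sequences only for limits of bounded density. For $n\le3$ bounded density is automatic. Theorem~\ref{thm:main} gives the precise statement.

\subsection{Strategy and overview of the paper}
The starting point is the parametrization by transport rays of \cite{PR,LPR}, which we extend to all dimensions. The ray direction is controlled only outside a part of the interface of area $O(\eps^2)$. As in \cite{PR} we extend it across this part with Lipschitz constant $C/\eps$. As in \cite{LR} we then use Stokes' theorem, which does not involve the curvature of the interface.

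Our extension is defined on all of $\R^n$. This allows us to separate sheets with different normals, and to prove that they cannot cross. For $p>1$ the optimal plan does not follow the rays, and we compare it with them by means of a test function that oscillates on the scale $\eps$.

For the upper bound we locally count the sheets of the limit by an integer-valued function. Level sets of its mollification are disjoint, even where the sheets touch. The non-crossing condition is what controls their curvature.

Sections~\ref{sec:def} and~\ref{sec:main} contain the definitions and results, and Section~\ref{sec:mtp} collects facts on mass transport. The two halves of the proof occupy Sections~\ref{sec:liminf} and~\ref{sec:limsup}. Section~\ref{sec:disc} describes what remains open.

\subsection*{Notation}
We write $\Ha=\Ha^{n-1}$ and $P_\theta=I-\theta\otimes\theta$. Matrices carry the Frobenius norm. We fix a smooth radial function $\rho$ of integral one that is positive in $B_1$ and zero elsewhere, and set
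\[
\rho_r=r^{-n}\rho(\cdot/r),\qquad \hh(t)=\int_{\{z_n<t\}}\rho\,dz .
\]
We identify $(n-1)$-currents of finite mass with vector measures by the Hodge star. The boundary then corresponds to the curl. Standard results on currents and $BV$ functions are used as in \cite{Fed,AFP}.

\section{Curvature varifolds and a generalized bending energy}\label{sec:def}

Let $\Sigma\subset\R^n$ be a bounded countably $(n-1)$-rectifiable set with Borel unit normal $\nn$, and let $k:\Sigma\to\{1,2,\dots\}$ be integrable. With $\mu=2k\,\Ha\res\Sigma$ we associate the measure $W_\mu$ on $\R^n\times\Sp$ given by
\[
\int\varphi\,dW_\mu=\int_\Sigma\big(\varphi(x,\nn)+\varphi(x,-\nn)\big)k\,d\Ha .
\]

\begin{definition}
Such a measure $\mu$ is a \emph{closed bilayer} if there is a field of symmetric matrices $A\in L^2(W_\mu)$ with $A(x,\theta)\theta=0$ such that, with $H=\tr A$,
\begin{equation}\label{eq:curv}
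\int\big(P_\theta\nabla_x\varphi+A\nabla_\theta\varphi-H\varphi\,\theta\big)\,dW_\mu(x,\theta)=0
\qquad\text{for all }\varphi\in C^1(\R^n\times\R^n).
\end{equation}
Its bending energy is
\[
\W_p(\mu):=\int Q_p(A)\,dW_\mu,\qquad Q_p(A):=\frac{p+3}{24}(\tr A)^2+\frac1{12}|A|^2 .
\]
\end{definition}

Testing with products $\zeta(x)\psi(\theta)$ shows that $A$ is unique. It is therefore odd in $\theta$, and $|A|$, $H\theta$ and $Q_p(A)$ are functions of $x$ alone. For a smooth closed hypersurface $A(x,\nn)=D\nn(x)$. Test functions of $(x,P_\theta)$ show that $\mu/2$ is an integral curvature varifold in the sense of Hutchinson \cite{Hut}, with $A_{ijl}=-(A_{ij}\theta_l+A_{il}\theta_j)$. For $n=3$ we have $Q_p=\frac{p+5}{24}H^2-\frac16K$, and for $n=2$ we have $Q_p=\frac{p+5}{24}H^2$.

Replacing $\varphi$ by $\theta_i\varphi$ in \eqref{eq:curv} and antisymmetrizing gives
\begin{equation}\label{eq:curl}
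\int\theta\wedge\big(\nabla_x\varphi+A\nabla_\theta\varphi\big)\,dW_\mu=0 .
\end{equation}

\begin{definition}
A closed bilayer $\mu$ has \emph{bounded density} if $\sup_{x,r}r^{1-n}\mu(B_r(x))<\infty$. It has \emph{no crossings} if there is $0\le g\in L^2(\mu)$ such that, for all $x,y$ outside a $\mu$-null set,
\begin{equation}\label{eq:nc}
1-\big(\nn(x)\cdot\nn(y)\big)^2\le|x-y|\,\big(g(x)+g(y)\big).
\end{equation}
\end{definition}

Condition \eqref{eq:nc} is a pointwise Sobolev condition in the style of Haj\l asz \cite{Haj}. It allows sheets to touch. It excludes two smooth sheets that meet transversally, because $g$ would have to grow like the inverse distance to their intersection.

\begin{lemma}\label{lem:dens}
If $n\le3$, every closed bilayer has bounded density.
\end{lemma}
\begin{proof}
This is the monotonicity formula, cf.\ \cite{Sim}. Let $X(x)=(x-x_0)/\max(|x-x_0|,r)^{n-1}$ with $\mu(\partial B_r(x_0))=0$. By \eqref{eq:curv}, $\int\operatorname{div}_\Sigma X\,d\mu=\int H\nn\cdot X\,d\mu$. For $n=2$ this gives $\mu(B_r(x_0))\le r\int|H|\,d\mu$. For $n=3$ it gives
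\begin{equation}\label{eq:mono}
2r^{-2}\mu(B_r(x_0))\le\frac1r\int_{B_r(x_0)}|H|\,d\mu+\frac18\int H^2\,d\mu ,
\end{equation}
and Young's inequality concludes the proof.
\end{proof}

We call $x_0$ a \emph{typical point} if, with $\nn_0=\nn(x_0)$ and $A_0=A(x_0,\nn_0)$, the following hold as $r\to0$.
\begin{itemize}
\item[(T1)] The rescalings of $W_\mu$ at $x_0$ converge to $k(x_0)$ copies of $\nn_0^\perp$ with each of the two orientations.
\item[(T2)] $\int_{B_r(x_0)\times\Sp}|A-(\theta\cdot\nn_0)A_0|\,dW_\mu=o(r^{n-1})$.
\item[(T3)] $\int_{B_r(x_0)}\big(1-(\nn\cdot\nn_0)^2\big)\,d\mu=o(r^n)$.
\end{itemize}
Almost every point is typical. For (T1) and (T2) this follows from rectifiability and Lebesgue differentiation. Property (T3) holds almost everywhere for every integral varifold whose first variation is a Radon measure \cite[5.7]{Bra}. For $H\in L^2$ the integral is even $O(r^{n+1})$ \cite[Theorem 5.2]{Men}.

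Finally let $\Mx f(x):=\sup_{r>0}r^{1-n}\int_{B_r(x)}|f|\,d\mu$. If $\mu$ has bounded density, $\Mx$ is dominated by the centred maximal operator of $\mu$, and hence is bounded on $L^2(\mu)$.

\section{Main results}\label{sec:main}

As in \cite{PR}, we write $u_\eps\to\mu$ if the functions $u_\eps$ are supported in a fixed ball and converge to $\mu$ as Radon measures. No condition is imposed on $v_\eps$.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $1\le p<\infty$ and $M>0$.
\begin{enumerate}
\item Let $u_\eps\to\mu$ and $\liminf_{\eps\to0}\G^p_\eps(u_\eps,v_\eps)<\infty$. Then $\mu$ is a closed bilayer of mass $M$, and
\[
\W_p(\mu)\le\liminf_{\eps\to0}\G^p_\eps(u_\eps,v_\eps).
\]
If $\mu$ has bounded density, then it has no crossings.
\item Let $\mu$ be a closed bilayer of mass $M$ with bounded density and no crossings. Then there are $(u_\eps,v_\eps)\in\K_\eps$ with $u_\eps\to\mu$ and $\G^p_\eps(u_\eps,v_\eps)\to\W_p(\mu)$.
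\end{enumerate}
In particular, for $n=2$ and $n=3$ the functionals $\G^p_\eps$ Gamma-converge to
\[
\G^p_0(\mu):=\begin{cases}\W_p(\mu)&\text{if $\mu$ is a closed bilayer of mass $M$ with no crossings,}\\ \infty&\text{otherwise.}\end{cases}
\]
\end{theorem}

The last statement follows from the first two and Lemma~\ref{lem:dens}. The main step towards part (2) is the following result.

\begin{theorem}\label{thm:approx}
Let $\mu$ be a closed bilayer with bounded density and no crossings. For small $r>0$ there are smooth closed embedded hypersurfaces $\Sigma_r$, within distance $3r$ of $\spt\mu$, whose second fundamental forms $A_r$ satisfy
\[
2\,\Ha\res\Sigma_r\to\mu\quad\text{and}\quad 2\int_{\Sigma_r}Q_p(A_r)\,d\Ha\to\W_p(\mu)\qquad\text{as }r\to0 .
\]
\end{theorem}

\begin{corollary}
Let $n\le3$ and let $\mu$ have mass $M$. Then $\G^p_0(\mu)$ is the infimum of $\liminf_j2\int_{\Sigma_j}Q_p\,d\Ha$ over all sequences of smooth closed embedded hypersurfaces in a fixed ball with $2\,\Ha\res\Sigma_j\to\mu$.
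\end{corollary}
\begin{proof}
One inequality is Theorem~\ref{thm:approx}. For the other, dilate $\Sigma_j$ to area $M/2$, take recovery sequences, and apply part (1) of Theorem~\ref{thm:main} to a diagonal sequence.
\end{proof}

For curves, relaxations of this kind were characterized by Bellettini and Mugnai \cite{BM}.

\begin{remark}
Let $n=3$. Letting $r\to0$ in \eqref{eq:mono} at a typical point gives $\int H^2\,d\mu\ge32\pi$. Moreover $Q_p\ge\frac{p+4}{24}H^2$. Both are equalities for a round sphere of multiplicity two. Hence the infimum of $\F^p_\eps$, over pairs with $u$ supported in a fixed sufficiently large ball, is
\[
(1+1/p)M+\tfrac{4\pi}3(p+4)\,\eps^2+o(\eps^2).
\]
\end{remark}

\section{The mass transport problem}\label{sec:mtp}

Recall that $d_p(u,v)^p$ is the minimum of $\int|x-y|^p\,d\pi$ over all measures $\pi$ with marginals $u$ and $v$. Let $\pi_0$ be optimal for $p=1$. By Kantorovich duality there is a $1$-Lipschitz function $\phi$ on $\R^n$ with $\phi(x)-\phi(y)=|x-y|$ for $\pi_0$-almost all $(x,y)$.

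A \emph{ray} is a maximal nondegenerate segment on which $\phi$ is affine with slope one. Let $\T$ be the set of relative interior points of rays. For $x\in\T$ we write the interior of its ray as $\{x+t\theta(x):L^-(x)<t<L^+(x)\}$, where $\theta(x)$ is the unit direction in which $\phi$ increases. Let $\T_\delta=\{x\in\T:\ \pm L^\pm(x)\ge\delta\}$. The following facts are classical \cite{CFM}; we include the short proofs.

\begin{lemma}\label{lem:rays}
We have $\theta=\nabla\phi$ on $\T$, so that a point of $\T$ lies on only one ray. On $\T_\delta$ the field $\theta$ is $\delta^{-1}$-Lipschitz and agrees with the gradient of a $C^{1,1}$ function. The end points of rays form a Lebesgue null set. If $L^-\le-a<0<b\le L^+$ at both $x$ and $x'$, then
\begin{equation}\label{eq:raymon}
\big(x-x'+b(\theta(x)-\theta(x'))\big)\cdot\big(x-x'-a(\theta(x)-\theta(x'))\big)\ge0 .
\end{equation}
\end{lemma}
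\begin{proof}
Write $\theta=\theta(x)$ and $\theta'=\theta(x')$. Since $\phi$ is $1$-Lipschitz,
\[
|x+b\theta-x'+a\theta'|+|x'+b\theta'-x+a\theta|\ge2(a+b).
\]
The sum of the squares of the two terms is therefore at least $2(a+b)^2$, which is \eqref{eq:raymon}. Taking $a=b=\delta$ gives the Lipschitz bound.

For $x\in\T_\delta$, comparison with the values $\phi(x\pm\delta\theta)$ gives $|\phi(x+z)-\phi(x)-\theta\cdot z|\le|z|^2/(2\delta)$. Thus $\theta=\nabla\phi$, and Whitney's theorem provides the $C^{1,1}$ function.

The sets $\{L^+=t\}$ are disjoint, so all but countably many are null. Their images under the countably Lipschitz maps $x\mapsto x+t\theta(x)$ are then null, and countably many of these images cover the upper end points. Lower end points are treated in the same way.
\end{proof}

Set $R_p(t):=(t^p-1)/p-(t-1)\ge0$. If $\pi$ is optimal for $d_p$, then
\begin{equation}\label{eq:split}
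\G^p_\eps=\G^1_\eps+\frac1{\eps^3}\int\big(|x-y|-\phi(x)+\phi(y)\big)\,d\pi+\frac1{\eps^2}\int R_p\Big(\frac{|x-y|}\eps\Big)\,d\pi ,
\end{equation}
because $\int(\phi(x)-\phi(y))\,d\pi=d_1(u,v)$. Both integrands are nonnegative.

\section{Proof of the lim-inf estimate}\label{sec:liminf}

We prove part (1) of Theorem~\ref{thm:main}. Passing to a subsequence, we assume that $\G^p_\eps(u_\eps,v_\eps)\le\Lambda$ converges to its lower limit. We mostly drop the index $\eps$, and write $u=\eps^{-1}\chi_U$ and $v=\eps^{-1}\chi_V$.

We may assume that $V$ is bounded and that $U$ is open with smooth boundary $S$. Indeed, fix $\eps$ and approximate $U$ in $L^1$ and in perimeter by smooth sets $U_j$ in a slightly larger ball \cite[Theorem 3.42]{AFP}. Dilate them so that $|U_j|=|U|$. Let $V_j$ be the union of $(V\cap B_j)\setminus U_j$ and a set of the missing volume, chosen outside $U_j\cup V$ in a fixed large ball. Then $\chi_{V_j}\to\chi_V$ in $L^1$ with converging $p$-th moments, so the energies converge. It remains to take $j=j(\eps)$ large.

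By \eqref{eq:split} we have $\G^1_\eps\le\Lambda$. Hence $\Ha(S)\le C$ and $d_1(u,v)\le C\eps$.

\subsection{Parametrization by rays}
Let $\nu$ be the inner normal of $U$. For $q\in S\cap\T$ set
\[
c(q)=\theta(q)\cdot\nu(q),\qquad\Psi(q,t)=q+t\theta(q).
\]
By Lemma~\ref{lem:rays}, $\Psi$ is countably Lipschitz, and $\theta$ has an approximate tangential differential $D^S\theta$ almost everywhere on $S\cap\T$.

\begin{lemma}\label{lem:jac}
The following holds for almost all $q\in S\cap\T$. If $c(q)=0$, the Jacobian of $\Psi$ at $(q,t)$ vanishes. If $c(q)>0$, let $A_\eps(q)$ be the linear map that equals $D^S\theta(q)$ on $T_qS$ and annihilates $\theta(q)$. Then $A_\eps$ is symmetric. For $L^-<t<L^+$ the matrix $I+tA_\eps$ is positive definite, and the Jacobian of $\Psi$ is $c\det(I+tA_\eps)$.
\end{lemma}
\begin{proof}
We may assume that $q$ is a density point of every set $S\cap\{L^-\le-a',\,L^+\ge b'\}$ with rational $a',b'>0$ that contains it. Let $\xi\in T_qS$, $\sigma\in\R$ and $L^-<-a<0<b<L^+$. Choose points $q_j=q+h_j\xi+o(h_j)$, $h_j\to0$, in such a set with $a'>a$ and $b'>b$. Applying \eqref{eq:raymon} to $q$ and $q_j+h_j\sigma\theta(q_j)$, we obtain
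\[
(\eta+b\,D^S\theta\,\xi)\cdot(\eta-a\,D^S\theta\,\xi)\ge0,\qquad\eta:=\xi+\sigma\theta .
\]
If $c=0$, the choice $\xi=\theta$, $\sigma=-1$ gives $D^S\theta\,\theta=0$, so $D\Psi$ is singular.

Let $c>0$. We have $\theta\cdot D^S\theta\,\xi=0$ because $|\theta|=1$. The form $\xi'\cdot D^S\theta\,\xi$ is symmetric on $T_qS$, because $\theta$ is the gradient of a $C^{1,1}$ function on each $\T_\delta$. Hence $A_\eps$ is symmetric. For an eigenvalue $\lambda$ the inequality above gives $(1+b\lambda)(1-a\lambda)\ge0$. Both factors are then nonnegative, and positivity follows. Finally $D\Psi(\xi,\sigma)=(I+tA_\eps)(\xi+\sigma\theta)$.
\end{proof}

Let $E$ be the set of those $q$ as in the lemma with $c(q)>0$. For $q\in E$ let $l(q)>0$ be the largest $l\le L^+(q)$ with $\Psi(q,t)\in U$ for $0<t<l$. As in \cite{PR} we introduce mass coordinates,
\[
\ma(q,t):=\frac c\eps\int_0^t\det(I+t'A_\eps)\,dt',\qquad m(q):=\ma(q,l(q)).
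\]
We set $m=0$ on $S\setminus E$. Let $\te(q,\cdot)$ be the inverse of $\ma(q,\cdot)$ on $[L^-,L^+]$, and let $X(q,s):=\Psi(q,\te(q,s))$.

\begin{proposition}\label{prop:param}
For almost all $q\in E$ we have $\ma(q,L^-)\le-m(q)$, and there is a function $\gamma_q:(\ma(q,L^-),0)\to[0,1]$ of integral $m(q)$, such that for bounded Borel functions $f$
\begin{gather}
\int fu=\int_E\int_0^mf(X(q,s))\,ds\,d\Ha,\qquad\int fv=\int_E\int\gamma_q(s)f(X(q,s))\,ds\,d\Ha,\label{eq:uv}\\
d_1(u,v)=\int_E\Big(\int_0^m\big(\te(q,s)-\te(q,-s)\big)\,ds+\Delta(q)\Big)\,d\Ha .\label{eq:d1}
\end{gather}
Here $\Delta(q):=\int|\gamma_q-\chi_{(-m,0)}|(s)\,|\te(q,s)-\te(q,-m)|\,ds$.
\end{proposition}
\begin{proof}
For $\pi_0$-almost all $(x,y)$, the points $x\in U$ and $y\notin\overline U$ lie in the interior of one ray. Let $q(x)$ be the first point of $S$ on the way from $x$ to $y$. Then $c(q(x))\ge0$. By Lemma~\ref{lem:jac} and the area formula, $q(x)\in E$ for almost all $x$. Thus $\Psi$ maps $\{q\in E,\ 0<t<l(q)\}$ injectively onto almost all of $U$, which gives the first formula.

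Split $E$ into Borel sets $E_j$ with $\operatorname{diam}E_j<\inf_{E_j}l$. Each $E_j$ meets a ray at most once. Let $v_j\le\eps^{-1}$ be the second marginal of $\pi_0\res\{q(x)\in E_j\}$. It is concentrated on the injective image of $\{q\in E_j,\ L^-<t<0\}$. Put $\gamma_q(s)=\eps v_j(X(q,s))$ for $q\in E_j$.

For every Borel set $E'\subset E_j$, the $v_j$-mass of the rays through $E'$ is $\int_{E'}m$. Hence $\int\gamma_q=m(q)$ for almost all $q$, and in particular $\ma(q,L^-)\le-m$. The formula for $v=\sum v_j$ follows. Finally
\[
d_1(u,v)=\int_E\Big(\int_0^m\te\,ds-\int\gamma_q\te\,ds\Big)d\Ha,
\]
and $\int(\chi_{(-m,0)}-\gamma_q)\te\,ds=\int(\chi_{(-m,0)}-\gamma_q)(\te-\te(q,-m))\,ds=\Delta$.
\end{proof}

\subsection{Estimate from below}
For $n=3$ the next two statements are essentially contained in \cite{LPR}.

\begin{lemma}\label{lem:tau}
Let $A$ be symmetric and $J(t)=\det(I+tA)$. Let $\tau$ be the inverse of $t\mapsto\int_0^tJ$ on the interval where $I+tA$ is positive definite. Then $\tau''(0)=-\tr A$ and $\tau'''(0)=12Q_1(A)$. Whenever $\sigma\ge0$ and $\tau(\pm\sigma)$ are defined,
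\[
\tau(\sigma)-\tau(-\sigma)\ge2\sigma+4Q_1(A)\sigma^3 .
\]
\end{lemma}
\begin{proof}
Let $\kappa_j(t)=\tr\big((A(I+tA)^{-1})^j\big)$. Then $J'=\kappa_1J$ and $\kappa_j'=-j\kappa_{j+1}$. Differentiating $\tau'=1/J(\tau)$ we find
\begin{gather*}
\tau''=-J^{-2}\kappa_1,\qquad\tau'''=J^{-3}(2\kappa_1^2+\kappa_2),\qquad\tau^{(4)}=-J^{-4}(6\kappa_1^3+7\kappa_1\kappa_2+2\kappa_3),\\
\tau^{(5)}=J^{-5}\big(24\kappa_1^4+46\kappa_1^2\kappa_2+22\kappa_1\kappa_3+7\kappa_2^2+6\kappa_4\big).
\end{gather*}
Since $\kappa_3^2\le\kappa_2\kappa_4$, we have $22|\kappa_1\kappa_3|\le\frac{121}6\kappa_1^2\kappa_2+6\kappa_4$. Hence $\tau^{(5)}\ge0$, and Taylor's formula gives the claim.
\end{proof}

Define $e:=1$ on $S\setminus E$, and
\[
e:=(m-1)^2+\Big(\frac1c-1\Big)m^2+\eps^2\frac{m^4}{c^3}\,Q_1(A_\eps)\qquad\text{on }E .
\]

\begin{proposition}\label{prop:lower}
We have $\ \eps^{-2}\int_Se\,d\Ha+\eps^{-3}\int_E\Delta\,d\Ha\le\G^1_\eps(u,v)\le\Lambda$.
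\end{proposition}
\begin{proof}
Since $\te(q,s)=\tau(\eps s/c)$ with $A=A_\eps(q)$, the inner integral in \eqref{eq:d1} is at least $\eps m^2/c+\eps^3m^4c^{-3}Q_1(A_\eps)$. Insert this in $\F^1_\eps-2M=\int_S(1-2m)\,d\Ha+\eps^{-1}d_1(u,v)$.
\end{proof}

For $0<\delta\le1/2$ let
\[
G_\delta:=\{q\in E:\ |m-1|\le\delta,\ 1-c\le\delta,\ \eps|A_\eps|\le\delta\},\qquad G:=G_{1/2}.
\]
Then $1+m\le C_\delta\,e$ on $S\setminus G_\delta$. For small $\delta$, Lemma~\ref{lem:tau} gives
\begin{equation}\label{eq:texp}
\te(q,s)=\frac{\eps s}c-\frac{\eps^2s^2}{2c^2}\tr A_\eps+O(\eps^3|A_\eps|^2)=\eps\big(s+O(\delta)\big)\qquad(q\in G_\delta,\ |s|\le m).
\end{equation}

On $G$ we have $\ma(q,l)\ge1/2$ and $\ma(q,L^-)\le-1/2$. Also $\det(I+tA_\eps)\le2^{n-1}$ for $|t|\le\eps$. Therefore $l$ and $-L^-$ are at least $2^{-n}\eps$ on $G$. By Lemma~\ref{lem:rays} and Kirszbraun's theorem, $\theta|_G$ has an extension
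\[
\Theta:\R^n\to\overline{B_1}\qquad\text{with Lipschitz constant }2^n/\eps .
\]
Let $N=D^S\Theta$, regarded as a matrix with $N\nu=0$, and let $\tilde A_\eps=\chi_Gm^2A_\eps$. Almost everywhere on $G$ we have $N=A_\eps P_\nu$. On $S\setminus G$ we have $|N|\le C/\eps$ and $e\ge1/C$. Hence, almost everywhere on $S$,
\begin{equation}\label{eq:pt}
\chi_{S\setminus G}+|\Theta-\nu|^2+\eps^2|N|^2+\eps|N-\tilde A_\eps|\le Ce .
\end{equation}

Write $\delta_j$ for the components of the tangential gradient $\nabla^S$. Stokes' theorem gives, for Lipschitz functions $f$,
\begin{equation}\label{eq:stokes}
\int_S(\nu_i\delta_jf-\nu_j\delta_if)\,d\Ha=0 .
\end{equation}
Take $f=\Theta_i\varphi(x,\Theta)$ and sum over $i$. With $\nabla^S\varphi=P_\nu\nabla_x\varphi+N^T\nabla_\theta\varphi$ this reads
\[
\int_S\Big((\nu\cdot\Theta)\nabla^S\varphi+\varphi N^T\nu-\nu\big(\varphi\tr N+\Theta\cdot\nabla^S\varphi\big)\Big)d\Ha=0 .
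\]
Now use \eqref{eq:pt} and the fact that $N^T\Theta=0$ on $G$. If $\varphi\in C^1$ vanishes for $x\notin B$, we obtain
\begin{equation}\label{eq:almost}
\Big|\int_S\big(P_\nu\nabla_x\varphi+N^T\nabla_\theta\varphi-(\tr N)\varphi\,\nu\big)(x,\Theta)\,d\Ha\Big|\le C_\varphi\int_{S\cap B}\Big(\sqrt e+\frac e\eps\Big)d\Ha .
\end{equation}

\subsection{Compactness, and the estimate for $p=1$}

\begin{proposition}\label{prop:cpt}
The measure $\mu$ is a closed bilayer of mass $M$, and $\W_1(\mu)\le\liminf\G^1_\eps$. The push-forwards of $\Ha\res S$ and of $\tilde A_\eps\Ha\res S$ under $x\mapsto(x,\Theta(x))$ converge to $W_\mu$ and $AW_\mu$.
\end{proposition}
\begin{proof}
For Lipschitz $\zeta$, Proposition~\ref{prop:param} gives
\[
\Big|\int\zeta u-\int_S\zeta\,d\Ha\Big|\le\sup|\zeta|\int_S|m-1|\,d\Ha+\operatorname{Lip}(\zeta)\,d_1(u,v)=O(\eps).
\]
Hence $\Ha\res S\to\mu$. Along a subsequence, the push-forwards of $\Ha\res S$ converge to a measure $W=\mu\otimes W_x$. By \eqref{eq:pt} the push-forwards under $(x,\nu(x))$ have the same limit, so each $W_x$ is a probability measure on $\Sp$.

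Fix $\ee\in\Sp$ and consider the currents $T_{\eps,t}=\nu\,\Ha\res(S\cap\{\Theta\cdot\ee>t\})$. By the slicing inequality,
\[
\int_0^1\mathbf M(\partial T_{\eps,t})\,dt\le\int_S|N|\,d\Ha\le C .
\]
For almost all $t$ the boundary masses are therefore bounded along a subsequence, and $W(\{\theta\cdot\ee=t\})=0$. For such $t$ let $Z=\{\theta\cdot\ee>t\}\subset\Sp$. By the Federer--Fleming closure theorem, the limit $\big(\int_Z\theta\,dW_x\big)\mu$ is an integer rectifiable current.

Choose countably many such caps $Z$ that form a base of the topology of $\Sp$. Note that $\int_Z\theta\,dW_x\ne0$ whenever $W_x(Z)>0$. It follows that $\mu=\vartheta\,\Ha\res\Sigma$ with $\Sigma$ rectifiable, and that
\[
\vartheta(x)\int_Z\theta\,dW_x\in\Z\,\nn(x)\qquad\text{for almost all $x$ and all these }Z .
\]
Shrinking $Z$ to a point shows that $\vartheta W_x=k_+\delta_{\nn}+k_-\delta_{-\nn}$ with integers $k_\pm\ge0$. Since $\nu\,\Ha\res S=\nabla\chi_U$ and $|U|=\eps M\to0$, we have $k_+=k_-$. Thus $W=W_\mu$.

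Next, $\int_SQ_1(\tilde A_\eps)\,d\Ha\le\G^1_\eps$ by Proposition~\ref{prop:lower}, and $Q_1$ is a positive definite quadratic form. By compactness and lower semicontinuity for measure-function pairs \cite[Theorem 4.4.2]{Hut}, the push-forwards of $\tilde A_\eps\Ha\res S$ converge along a subsequence to $AW$, with $\int Q_1(A)\,dW\le\liminf\G^1_\eps$. The field $A$ is symmetric and $A\theta=0$.

By \eqref{eq:pt} we have $\|N-\tilde A_\eps\|_{L^1(S)}\le C\eps$, and the right-hand side of \eqref{eq:almost} is $O(\eps)$. In the limit we obtain \eqref{eq:curv}. Since $W$ and $A$ are determined by $\mu$, the whole sequence converges.
\end{proof}

\subsection{Absence of crossings}
The first step below uses the fact that slices of a current depend in a $BV$ manner on the slicing parameter, as in \cite{AK}.

\begin{proposition}
If $\mu$ has bounded density, then it has no crossings.
\end{proposition}
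\begin{proof}
Since $\int_S|N|^2\le C$, the measures $|N|\,\Ha\res S$ converge along a subsequence to $a\mu$ with $a\in L^2(\mu)$. Let $x_1\ne x_2$ be typical points. Choose their normals $\theta_1,\theta_2$ with $\theta_1\cdot\theta_2\ge0$, and suppose that $\alpha:=|\theta_1-\theta_2|>0$. We show that
\begin{equation}\label{eq:alpha}
\alpha^2\le C|x_1-x_2|\,\big(\Mx a(x_1)+\Mx a(x_2)\big).
\end{equation}
This gives \eqref{eq:nc} with $g=C\Mx a$.

\emph{Step 1: the sheet through $x_i$ extends to larger scales.} Write $x-x_i=y+h_i\theta_i$ with $y\perp\theta_i$, and let $B_s'$ be the centred ball of radius $s$ in $\theta_i^\perp$. Define
\[
\psi_{i,s}(x,\theta)=\Big(1-\frac{20|\theta-\theta_i|}\alpha\Big)_+\Big(1-\frac{20|\theta\cdot(x-x_i)|}{\alpha s}\Big)_+,\qquad f_{i,s}(x)=\psi_{i,s}(x,\Theta(x)).
\]
If $\psi_{i,s}>0$ and $|y|\le2s$, then $\theta\cdot\theta_i\ge9/10$ and $|h_i|\le\alpha s/5$. In particular $x\in B_{3s}(x_i)$. On this ball $|\nabla^Sf_{i,s}|\le C\alpha^{-1}(|N|+|\Theta-\nu|/s)$, so that
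\begin{equation}\label{eq:varf}
\limsup_{\eps\to0}\int_{S\cap B_{3s}(x_i)}|\nabla^Sf_{i,s}|\,d\Ha\le Cs^{n-1}\Mx a(x_i)/\alpha .
\end{equation}

Let $I_{i,s}(y)$ be the sum of $\operatorname{sign}(\nu\cdot\theta_i)f_{i,s}$ over the points of $S$ above $y$. By the area formula, $\int\zeta I_{i,s}\,dy=\int_S\zeta(y)f_{i,s}\,\nu\cdot\theta_i\,d\Ha$. Applying \eqref{eq:stokes} to $\zeta(y)f_{i,s}$ shows that the variation of $I_{i,s}$ in $B'_{2s}$ is at most $C$ times the integral in \eqref{eq:varf}.

As $\eps\to0$, the mean of $I_{i,s}$ over $B'_\sigma$ converges to
\[
\bar I(s,\sigma):=|B'_\sigma|^{-1}\int_{\{|y|<\sigma\}}\psi_{i,s}\,\theta\cdot\theta_i\,dW_\mu .
\]
(The set $\{|y|=\sigma\}$ does not contribute, by the area formula.) This quantity is nondecreasing in $s$. With the Poincar\'e inequality we obtain
\[
\bar I(2s,2s)\ge\bar I(s,2s)\ge\bar I(s,s)-Cs\,\Mx a(x_i)/\alpha .
\]
By (T1), $\bar I(s,s)\to k(x_i)\ge1$ as $s\to0$. Summing over dyadic scales and using the Poincar\'e inequality once more, we find for every $r>0$
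\begin{equation}\label{eq:cover}
\limsup_{\eps\to0}\int_{B'_{2r}}(1-I_{i,r})_+\,dy\le Cr^n\Mx a(x_i)/\alpha .
\end{equation}

\emph{Step 2: two such sheets would meet.} Take $r=20|x_1-x_2|/\alpha$ and write $f_i=f_{i,r}$. Note that $f_1f_2=0$. Let $\Pi$ be the plane spanned by $\theta_1$ and $\theta_2$. For almost all $z\in\Pi^\perp$ with $|z|<r/2$, the section $\Gamma_z=S\cap(x_1+z+\Pi)$ consists of finitely many smooth closed curves. We orient them as the boundary of the section of $U$.

Let $t_i$ be the coordinate of $x-x_i$ along the direction in $\Pi$ orthogonal to $\theta_i$. Then $(z,t_i)$ are isometric coordinates for $y$, and $|t_i|\le r$ implies $|y|\le2r$. Call $z$ \emph{$i$-spanning} if some arc of $\Gamma_z\cap\{f_i>0,\ |t_i|<r\}$ joins $\{t_i=-r\}$ to $\{t_i=r\}$.

On such an arc $|h_i|\le\alpha r/5$. The sine of the angle between $\theta_1$ and $\theta_2$ is at least $\alpha/\sqrt2$. At the two ends of the arc the other height $h_{3-i}$ therefore has opposite signs, and modulus at least $\alpha r(2^{-1/2}-\frac15-\frac1{20})>\alpha r/5$. So the arc traverses the parallelogram $\{|h_1|,|h_2|\le\alpha r/5\}$ between two opposite sides. Arcs for $i=1$ and $i=2$ would intersect, contradicting $f_1f_2=0$. Hence, for some $i=i(\eps)$, the set $Z$ of those $z$ that are not $i$-spanning has at least half of the total measure. (For $n=2$ there is only one section.)

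For $z\in Z$ integrate by parts on each component of $\Gamma_z\cap\{f_i>0,\ |t_i|<r\}$. One of the primitives $t_i\pm r$ produces no boundary terms. Thus
\[
\Big|\int_{-r}^rI_{i,r}\,dt_i\Big|=\Big|\int_{\Gamma_z\cap\{|t_i|<r\}}f_i\,dt_i\Big|\le2r\int_{\Gamma_z\cap B_{3r}(x_i)}|\nabla^Sf_i|\,d\Ha^1 .
\]
Integrate over $Z$, use the coarea inequality, and combine the result with \eqref{eq:varf} and \eqref{eq:cover}. This gives $r^{n-1}\le Cr^n(\Mx a(x_1)+\Mx a(x_2))/\alpha$, which is \eqref{eq:alpha}.
\end{proof}

\subsection{The case $p>1$}
Let $\pi$ be optimal for $d_p$. In view of \eqref{eq:split} and Proposition~\ref{prop:cpt}, the proof of part (1) is completed by the following estimate.

\begin{proposition}\label{prop:p}
We have $\displaystyle\ \liminf_{\eps\to0}\frac1{\eps^2}\int R_p\Big(\frac{|x-y|}\eps\Big)d\pi\ge\frac{p-1}{24}\int H^2\,d\mu$.
\end{proposition}

We first show that $U$ is flat on the scale $\eps$ near most points. For large $L$ let
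\[
G^L:=\Big\{q\in G_{1/L}:\ \int_{S\cap B_s(q)}e\,d\Ha\le L^{-1}\Ha(S\cap B_s(q))\ \text{ for all }s>0\Big\}.
\]
The weak maximal inequality for $\Ha\res S$ and Proposition~\ref{prop:lower} give
\begin{equation}\label{eq:GL}
\int_{S\setminus G^L}(1+m)\,d\Ha\le C_L\eps^2 .
\end{equation}
We write $o_L$ for quantities that tend to zero as $L\to\infty$, uniformly in small $\eps$. Constants depend on $L$ only where this is indicated.

\begin{lemma}\label{lem:flat}
Let $q\in G^L$. Within $\{z\in B_5:|z\cdot\theta(q)|<2\}$, the sets $\eps^{-1}(U-q)$ and $\{z\cdot\theta(q)>0\}$ differ by a set of volume $o_L$.
\end{lemma}
\begin{proof}
Take a sequence of such configurations with $L\to\infty$. Rescale and rotate so that $\eps=1$, $q=0$ and $\theta(q)=e_n$. Let $\mathsf a(s)=\Ha(S\cap B_s)$. By \eqref{eq:pt}, $\Ha((S\setminus G)\cap B_s)\le C\mathsf a(s)/L$. The points of $G$ carry disjoint segments of length $2^{-n}$ in $U$, on which the Jacobian of $\Psi$ is bounded below. Hence $\mathsf a(s)\le C(1+s)^n$, and $\int_{S\cap B_s}e\to0$ for every $s$.

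For $s\le2^{-n-3}$ we have $\nu\cdot e_n\ge1/4$ on $G\cap B_{2s}$. Let $\zeta$ be a cut-off function between $B_s$ and $B_{2s}$. By the divergence theorem and the relative isoperimetric inequality,
\[
\tfrac14\mathsf a(s)-\tfrac CL\mathsf a(2s)\le\int_S\zeta\,\nu\cdot e_n\le\tfrac Cs\min\big(|B_{2s}\cap U|,|B_{2s}\setminus U|\big)\le\tfrac Cs\,\mathsf a(2s)^{n/(n-1)} .
\]
If $s^{1-n}\mathsf a(s)$ were below a dimensional constant at one such scale, iteration would make it tend to zero. This is impossible because $S$ is smooth and $0\in S$.

Along a subsequence, $\Theta$, $\phi-\phi(0)$, $U$ and $\Ha\res S$ converge locally to limits $\Theta_\infty$, $\phi_\infty$, $U_\infty$ and $\mu_\infty$. We have just seen that $0\in\spt\mu_\infty$. By \eqref{eq:pt}, $\nabla\chi_{U_\infty}=\Theta_\infty\mu_\infty$. For every $\delta$, each $x\in\spt\mu_\infty$ is a limit of points of $G_\delta$. Hence $|\Theta_\infty(x)|=1$, and \eqref{eq:texp} gives
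\begin{equation}\label{eq:unit}
\phi_\infty(x+t\Theta_\infty(x))=\phi_\infty(x)+t\qquad\text{for }|t|\le1 .
\end{equation}

Let $W_\infty$ be the push-forward of $\mu_\infty$ under $(x,\Theta_\infty(x))$. By \eqref{eq:almost}, $\int P_\theta\nabla_x\varphi\,dW_\infty=0$. So $W_\infty$ is invariant under the maps $(x,\theta)\mapsto(x+P_\theta b,\theta)$, $b\in\R^n$. Thus $\spt\mu_\infty$ is a union of hyperplanes, on each of which $\Theta_\infty$ is a constant normal. Distinct ones cannot meet, so all are orthogonal to $e_n$.

Consequently $U_\infty$ is a locally finite union of slabs or half-spaces, one of which lies directly above $\{z_n=0\}$. Consecutive boundary planes have opposite normals. By \eqref{eq:unit} their distance is at least $2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:p}]
\emph{Step 1: a test function.} Fix $Y\in C_c^\infty(\R^n;\R^n)$, a small $\sigma>0$, and $\psi\in C_c^\infty((4\sigma,1-4\sigma))$ with $\int\psi=0$. Constants may depend on these data. Define a smooth function $\Phi$, supported in $(\hh(4\sigma-1),\hh(-4\sigma))$, by $\Phi(\hh(t))\hh'(t)=\int_0^{1+t}\psi$ for $-1<t<0$. Set
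\[
w=\rho_\eps*\chi_U,\qquad f=\eps\,\Phi(w)\,Y\cdot\nabla w .
\]
Then $|f|+\eps|\nabla f|+\eps^2|\nabla^2f|\le C$.

Let $q\in G^L$, $\theta=\theta(q)$, and let $x'\in B_{4\eps}(q)$ have \emph{height} $t=(x'-q)\cdot\theta/\eps$. By Lemma~\ref{lem:flat}, for $|t|\le1$ the function $w$ agrees with $\hh(t)$ up to $o_L$, together with its scaled derivatives. Moreover $w\le\hh(3\sigma-1)+o_L$ if $|t+1|\le3\sigma$, and $w\ge\hh(-3\sigma)-o_L$ if $-3\sigma\le t\le2+\sigma$. For large $L$ it follows that
\begin{align}
f(x')&=0&&\text{if $|t+1|\le3\sigma$ or }-3\sigma\le t\le2+\sigma,\label{eq:f0}\\
\eps\nabla f(x')&=\psi(1+t)(Y(q)\cdot\theta)\theta+o_L+O(\eps)&&\text{if }-1-\sigma\le t\le\sigma.\label{eq:f1}
\end{align}

\emph{Step 2: comparison of two plans.} For $x=X(q,s)\in U$ let $x^*=X(q,s-m)$. By \eqref{eq:f0} and \eqref{eq:texp}, for $q\in G^L$ the function $f(X(q,s))$ vanishes where $|\te(q,s)-\te(q,-m)|\le\sigma\eps$. Hence
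\[
\Big|\int(\gamma_q-\chi_{(-m,0)})(s)f(X(q,s))\,ds\Big|\le C\Delta(q)/\eps .
\]
With \eqref{eq:uv}, \eqref{eq:GL} and Proposition~\ref{prop:lower}, this gives $\int fv=\int f(x^*)u\,dx+O_L(\eps^2)$.

Let $\PP$ be the set of pairs $(x,y)$ with $q(x)\in G^L$ and $\big||x-y|-\eps\big|\le\eps/L$. By \eqref{eq:GL} and \eqref{eq:split} its complement has $\pi$-measure $O_L(\eps^2)$. Therefore
\begin{equation}\label{eq:compare}
\int_\PP\big(f(y)-f(x^*)\big)\,d\pi=O_L(\eps^2).
\end{equation}
On $\PP$ define
\[
z=\frac{|x-y|-\eps}{\eps^2},\qquad z^*=\frac{|x-x^*|-\eps}{\eps^2},\qquad\omega=\frac{x-y}{|x-y|}.
\]
There $\eps^{-2}R_p(|x-y|/\eps)\ge(\frac{p-1}2-o_L)z^2$. By \eqref{eq:texp},
\begin{equation}\label{eq:zstar}
z^*=\frac{m-c}{c\,\eps}-\frac m{c^2}\Big(s-\frac m2\Big)\tr A_\eps+O(\eps|A_\eps|^2).
\end{equation}
Hence $z$ and $z^*$ are bounded in $L^2(\pi\res\PP)$.

If $s>1-2\sigma$, then $x^*$ and $y$ have heights in $[-3\sigma,2+\sigma]$. By \eqref{eq:f0} these pairs do not contribute to \eqref{eq:compare}.

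If $s\le1-2\sigma$, the point $x+b\theta$ with $b=\sigma\eps$ lies on the ray of $x$. So $\phi(y)\ge\phi(x)+b-|x+b\theta-y|$, and
\[
|x-y|-\phi(x)+\phi(y)\ge|x-y|+b-|x-y+b\theta|\ge\frac{b|x-y|}{2(b+|x-y|)}\,|\omega-\theta|^2 .
\]
By \eqref{eq:split}, the integral of $|\omega-\theta|^2$ over these pairs is at most $C\eps^2$. Since
\[
x^*-y=|x-y|(\omega-\theta)+\eps^2(z-z^*)\theta,
\]
the integral of $|x^*-y|^2$ is at most $C\eps^4$. We now expand $f$ at $x^*$, which has height $s-1+o_L$. Using \eqref{eq:f1} and $\theta\cdot(\omega-\theta)=-|\omega-\theta|^2/2$, and dividing \eqref{eq:compare} by $\eps$, we obtain
\begin{equation}\label{eq:zz}
\int_\PP\psi(s)(Y(q)\cdot\theta)(z-z^*)\,d\pi=o_L+O_L(\eps).
\end{equation}

\emph{Step 3: conclusion.} In the integral containing $z^*$ we may drop the restriction on $|x-y|$, with an error $O_L(\eps)$ by the Cauchy--Schwarz inequality. Since $\int\psi=0$, the terms of \eqref{eq:zstar} that do not depend on $s$ then integrate to zero. The remainder term contributes $O(\eps)$, and $\chi_{G^L}mc^{-2}A_\eps-\tilde A_\eps\to0$ in $L^1(S)$. By Proposition~\ref{prop:cpt},
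\[
\int_\PP\psi(s)(Y\cdot\theta)z^*\,d\pi\to-\int_0^1s\psi\,ds\int H\,Y\cdot\theta\,dW_\mu .
\]
Now use \eqref{eq:zz} and the inequality $z^2\ge-2z\psi\,Y\cdot\theta-(\psi\,Y\cdot\theta)^2$. We find
\[
\liminf_{\eps\to0}\int_\PP z^2\,d\pi\ge2\int_0^1s\psi\,ds\int H\,Y\cdot\theta\,dW_\mu-\int_0^1\psi^2\,ds\int(Y\cdot\theta)^2\,dW_\mu-o_L .
\]
Let $L\to\infty$. Then let $\psi\to s-\frac12$ in $L^2(0,1)$ and $Y\to H\theta$ in $L^2(\mu)$. The right-hand side tends to $\frac1{12}\int H^2\,d\mu$, and the proposition follows.
\end{proof}

\section{The lim-sup estimate}\label{sec:limsup}

\subsection{Smooth hypersurfaces}
The first construction is a variant of those in \cite{PR,LPR}.

\begin{proposition}\label{prop:smooth}
Let $\Sigma$ be a smooth closed embedded hypersurface of area $M/2$, and $\mu=2\,\Ha\res\Sigma$. There are $(u_\eps,v_\eps)\in\K_\eps$, supported within $O(\eps)$ of $\Sigma$, with $u_\eps\to\mu$ and $\limsup\G^p_\eps(u_\eps,v_\eps)\le\W_p(\mu)$.
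\end{proposition}
\begin{proof}
Choose a smooth unit normal $\nn$, and let $\tau_x$ be the function of Lemma~\ref{lem:tau} for $A=D\nn(x)$. In the coordinates $(x,s)\mapsto x+\tau_x(\eps s)\nn(x)$ the volume element is $\eps\,ds\,d\Ha(x)$. With $\eta=\eps H(x)$ we have
\[
\eps^{-1}\tau_x(\eps s)=s-\tfrac12\eta s^2+2\eps^2Q_1(A)s^3+O(\eps^3).
\]
Set $U=\{|s|<1\}$ and $V=\{1<s<2+\eta\}\cup\{-2+\eta<s<-1\}$. Both have volume $\eps M$. We transport $U$ to $V$ by $s\mapsto s+1+\eta$ for $s>-\eta$, and by $s\mapsto s-1+\eta$ for $s<-\eta$. Let $\ell$ be the distance travelled, divided by $\eps$.

We compute per unit area of $\Sigma$, up to errors $O(\eps^3)$. The boundary of $U$ consists of two normal graphs with gradient $O(\eps^2)$. Its area is
\[
\frac1{\tau_x'(\eps)}+\frac1{\tau_x'(-\eps)}=2+2\eta^2-12\eps^2Q_1(A).
\]
Integrating the expansion of $\tau_x$ gives $\int_{-1}^1\ell\,ds=2-2\eta^2+14\eps^2Q_1(A)$. Finally $\ell=1+\eta(\pm\frac12-s)+O(\eps^2)$ on the two halves, so that $\int_{-1}^1R_p(\ell)\,ds=\frac{p-1}{12}\eta^2$.

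The three terms add up to $4+2\eps^2Q_p(A)$. Since $\ell^p/p=\ell+R_p(\ell)+1/p-1$, we conclude that $\G^p_\eps\le2\int_\Sigma Q_p(A)\,d\Ha+O(\eps)$.
\end{proof}

Part (2) of Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:approx}. Dilate $\Sigma_r$ to area $M/2$, apply Proposition~\ref{prop:smooth}, and let $r=r(\eps)\to0$ slowly enough. Part (1) turns the resulting upper bound into a limit. It remains to prove Theorem~\ref{thm:approx}.

\subsection{Counting the sheets}
Let $\mu$ be a closed bilayer and $W=W_\mu$. For $\ee\in\Sp$ and $t\ge0$, define an integer rectifiable current $\xi^{\ee,t}$ by
\[
\int\zeta\,d\xi^{\ee,t}=\int_{\{\theta\cdot\ee>t\}}\zeta(x)\,\theta\,dW .
\]
Use \eqref{eq:curl} with $\varphi=\zeta(x)\chi(\theta\cdot\ee)$, where $\chi$ approximates a step function. For open sets $O$ we obtain
\begin{equation}\label{eq:bdry}
\|\partial\xi^{\ee,t}\|(O)\le C\liminf_{h\downarrow0}\frac1h\int_{O\times\{t<\theta\cdot\ee<t+h\}}|A|\,dW .
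\end{equation}

\begin{lemma}\label{lem:parity}
There is $w_0\in BV(\R^n;\Z)$ whose jump is odd precisely on $\{x\in\Sigma:k(x)\text{ odd}\}$, up to $\Ha$-null sets.
\end{lemma}
\begin{proof}
Write $\xi^\ee=\xi^{\ee,0}$. By \eqref{eq:bdry} and Fatou's lemma,
\[
\int_{\Sp}\|\partial\xi^\ee\|(O)\,d\ee\le C\int_O|A|\,d\mu .
\]
For almost all $\ee$, the current $\xi^\ee$ is therefore integral, by the boundary rectifiability theorem, and it has multiplicity $k$ almost everywhere on $\Sigma$. Two such currents differ by twice an integral current. So the set $Z$ where $\partial\xi^\ee$ has odd multiplicity does not depend on $\ee$, up to $\Ha^{n-2}$-null sets.

Now $\Ha^{n-2}(Z)<\infty$, hence $\mu(Z)=0$. Also $\Ha^{n-2}(Z)\le C\int_O|A|\,d\mu$ for every open $O\supset Z$. Thus $\Ha^{n-2}(Z)=0$, and $\partial\xi^\ee$ is twice an integral cycle. By the cone construction this cycle equals $\partial T$ for an integral current $T$. Then $\xi^\ee-2T$ is an integral cycle with compact support, and so it is the derivative of some $w_0\in BV(\R^n;\Z)$.
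\end{proof}

\begin{lemma}\label{lem:pot}
Let $\xi$ be an integral $(n-1)$-current with compact support, and let $B$ be an open ball of radius $r$. There is $w\in BV(B;\Z)$ with $|\nabla w-\xi|(B)\le Cr\,\|\partial\xi\|(B)$.
\end{lemma}
\begin{proof}
This is the averaging argument of Federer and Fleming. Let $r=1$. For $x_0\in B$ consider the homotopy $x\mapsto x_0+t(x-x_0)$, $1\le t\le\lambda$. It sweeps $\xi$ to an integer-valued function $w$, which we take with the appropriate sign.

A point is mapped into $B$ at time $t$ only if it lies in $B\cap B_{2/t}(x_0)$. The homotopy formula thus gives
\[
|\nabla w-\xi|(B)\le C\lambda^{n-1}|\xi|(B_{2/\lambda}(x_0))+C\int_1^\lambda t^{n-3}\,\|\partial\xi\|(B\cap B_{2/t}(x_0))\,dt .
\]
The average of the right-hand side over $x_0\in B$ is at most $C\lambda^{-1}\mathbf M(\xi)+C\|\partial\xi\|(B)$. Choose $x_0$ accordingly, subtract a median from $w$, and let $\lambda\to\infty$, using compactness in $BV$.
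\end{proof}

\subsection{The general case}
We prove Theorem~\ref{thm:approx}. Let $g$ be as in \eqref{eq:nc}; we may assume that $g\ge|A|$. Constants now depend on $n$ and on the density bound. The division into good and bad balls follows the pattern of Bethuel's density theorem \cite{Bet}.

\medskip\noindent\emph{Step 1: local counting functions.}
Let $x_j$ run through the lattice $n^{-1/2}r\Z^n$, and put $B^j=B_{2r}(x_j)$. Let $\eta_j\ge0$ be a smooth partition of unity with $\spt\eta_j\subset B_r(x_j)$ and $r|\nabla\eta_j|+r^2|\nabla^2\eta_j|\le C$. Choose $\ee_j\in\Sp$ minimizing $\int_{B^j}(1-(\nn\cdot\ee)^2)\,d\mu$, and set
\begin{align*}
\omega_j&=r^{2-n}\int_{B^j}g\,d\mu,\\
\beta_j&=r^{1-n}\int_{B^j}\big(1-(\nn\cdot\ee_j)^2\big)\,d\mu+r^{2-n}\int_{B^j\cap\{|\nn\cdot\ee_j|<9/10\}}|A|\,d\mu .
\end{align*}
Apply \eqref{eq:nc} with a point $y\in B^j$ at which $g$ does not exceed its average. This shows that
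\begin{equation}\label{eq:beta}
\beta_j\le C\omega_j .
\end{equation}
Also $\mu(B^j\cap\{|\nn\cdot\ee_j|<9/10\})\le C\beta_jr^{n-1}$.

By \eqref{eq:bdry} there is $t\in(\frac12,\frac9{10})$ such that $\xi^j:=\xi^{\ee_j,t}$ is integral and $\|\partial\xi^j\|(B^j)\le C\beta_jr^{n-2}$. Lemma~\ref{lem:pot} provides $w^j\in BV(B^j;\Z)$ with
\begin{equation}\label{eq:wj}
|\nabla w^j-\xi^j|(B^j)\le C\beta_jr^{n-1}.
\end{equation}
The jump of $w^j-w_0$ is even outside a set of area $C\beta_jr^{n-1}$. By the Poincar\'e inequality, after adding $1$ to $w^j$ if necessary, $w^j-w_0$ is even outside a subset of $B^j$ of volume $C\beta_jr^n$.

Call $j$ \emph{good} if $\omega_j\le\delta$, and \emph{bad} otherwise. The small constant $\delta$ depends only on $n$ and the density bound, and the constants in this step do not depend on it. For good $j$ define, on $B_r(x_j)$,
\[
w^j_r=\rho_r*w^j,\qquad F_j=\cos(\pi w^j_r).
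\]
Since $|\nabla w^j|(B^j)\le Cr^{n-1}$, we have $r^l|\nabla^lw^j_r|\le C$ for $l=1,2,3$. We need two properties of these functions.

First, let $i$ and $j$ be good and $x\in B_r(x_i)\cap B_r(x_j)$. Where both $|\nn\cdot\ee_i|$ and $|\nn\cdot\ee_j|$ are at least $9/10$, we have $\xi^i=\pm\xi^j$, with the sign of $\ee_i\cdot\ee_j$. By \eqref{eq:wj} and the Poincar\'e inequality, $w^i\mp w^j$ is within $C(\beta_i+\beta_j)r^n$ of an integer in $L^1(B_r(x))$. For small $\delta$ this integer is even, by comparison with $w_0$. Therefore
\begin{equation}\label{eq:match}
r^l|\nabla^l(F_i-F_j)|(x)\le C(\beta_i+\beta_j),\qquad l=0,1,2 .
\end{equation}

Second, if $j$ is good, $x\in B_r(x_j)$ and $|F_j(x)|\le2/3$, then
\begin{equation}\label{eq:nondeg}
\ee_j\cdot\nabla w^j_r(x),\quad|\nabla F_j(x)|,\quad\rho_r*\mu(x)\ \ge\ \frac1{Cr}.
\end{equation}
Indeed $\dist(w^j_r(x),\Z)\ge1/4$, and this forces $\rho_r*|\nabla w^j|(x)\ge1/(Cr)$. Otherwise rescaling would give integer-valued functions on $B_1$, with bounded variation, for which $\int\rho\,d|\nabla w|\to0$. After subtracting integers, a subsequence would converge in $L^1$ to a constant integer, a contradiction. Now \eqref{eq:nondeg} follows from \eqref{eq:wj} and $\ee_j\cdot\xi^j\ge\frac12|\xi^j|$, if $\delta$ is small.

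\medskip\noindent\emph{Step 2: the bad balls, and the choice of $\Sigma_r$.}
By the density bound, the set $\{g\le\delta/(Cr)\}$ contributes at most $\delta/2$ to $\omega_j$. For bad $j$ it follows that $\int_{B^j\cap\{g>\delta/(Cr)\}}g^2\,d\mu\ge\delta^2r^{n-3}/C$. Since $g\in L^2(\mu)$, the number of bad indices is $o(r^{3-n})$. In particular, for $n\le3$ and small $r$ there are none. The union $O$ of the bad balls $B_r(x_j)$ satisfies $|O|=o(r^3)$.

For bad $j$ let $F_j(x)=a_j+b_j\cdot(x-x_j)/r$, where the pairs $(a_j,b_j)$ are independent and uniformly distributed in the unit ball of $\R^{1+n}$. Set
\[
F=\sum_j\eta_jF_j .
\]
Then $F$ is smooth and $r|\nabla F|+r^2|\nabla^2F|\le C$. At distance more than $3r$ from $\spt\mu$ all relevant $\beta_j$ vanish, and $|F|=1$.

We claim that at every point $x$
\begin{equation}\label{eq:exp}
\mathbb E\Big[\frac{\chi_{\{|F(x)|\le1/2\}}}{r|\nabla F(x)|}\Big]\le C .
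\end{equation}
Suppose first that $\eta_j(x)\le\delta^2$ for all bad $j$. For these $j$ we have $r|\nabla\eta_j|\le C\sqrt{\eta_j}\le C\delta$. By \eqref{eq:match}, $(F,r\nabla F)(x)$ is then within $C\delta$ of $(F_i,r\nabla F_i)(x)$ for a good $i$, and \eqref{eq:nondeg} gives the claim.

Otherwise $\eta_j(x)>\delta^2$ for some bad $j$. The pair $(F_j(x),b_j)$ has a bounded density with bounded support. If $F_j(x)$ and the other $F_i$ are fixed, $r\nabla F(x)$ equals $\eta_j(x)b_j$ plus a constant. The claim follows because $|b|^{-1}$ is locally integrable in $\R^n$.

The second fundamental form of a level set of $F$ is bounded by $Cr^{-2}/|\nabla F|$. By \eqref{eq:exp} and the coarea formula, for some choice of the $(a_j,b_j)$,
\[
\int_{-1/2}^{1/2}\int_{\{F=t\}\cap O}\Big(1+\frac{r^{-4}}{|\nabla F|^2}\Big)d\Ha\,dt\le Cr^{-3}|O|\to0 .
\]
By Sard's theorem we can choose regular values $t_r\in[-\frac12,\frac12]$ such that $\Sigma_r:=\{F=t_r\}$ satisfies
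\begin{equation}\label{eq:badsmall}
\int_{\Sigma_r\cap O}(1+|A_r|^2)\,d\Ha\to0 .
\end{equation}
The set $\Sigma_r$ is a smooth closed embedded hypersurface within distance $3r$ of $\spt\mu$.

\medskip\noindent\emph{Step 3: the curvature outside $O$.}
Let $x\in\Sigma_r\setminus O$. Let $\beta$ be the largest $\beta_i$ with $x\in B_r(x_i)$. Fix one such index $j$ and write $w_r=w^j_r$ and $\ee=\ee_j$. By \eqref{eq:match} we have $|F_j(x)|\le2/3$, so \eqref{eq:nondeg} applies, and $|\nabla F(x)|\ge1/(Cr)$. Together with $|\nabla^2F|\le Cr^{-2}$ this implies
\begin{equation}\label{eq:area}
\Ha\big((\Sigma_r\setminus O)\cap B_r(x')\big)\le Cr^{n-1}\qquad\text{for all }x'.
\end{equation}

Let $a,b$ be unit tangent vectors of $\Sigma_r$ at $x$. By \eqref{eq:match}, both $a\cdot\nabla w_r$ and $b\cdot\nabla w_r$ are $O(\beta/r)$, and
\[
A_r(a,b)=\pm\frac{\nabla^2w_r(a,b)}{|\nabla w_r|}+O(\beta/r).
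\]
Let $\chi=\chi(\theta\cdot\ee)$ be a smooth cut-off that equals $1$ for $\theta\cdot\ee\ge\frac9{10}$ and $0$ for $\theta\cdot\ee\le\frac12$. Below, $\rho_r$ is evaluated at $x-x'$ and integrals are taken with respect to $W(x',\theta)$. By \eqref{eq:wj},
\begin{align*}
\nabla w_r(x)&=\int\rho_r\,\chi\,\theta\,dW+O(\beta/r),\\
\nabla^2w_r(a,b)&=\int(a\cdot\nabla\rho_r)(b\cdot\theta)\chi\,dW+O(\beta/r^2).
\end{align*}
The definition of $\beta$ gives $\int_{B_r(x)\times\Sp}\chi|\theta-\ee|^2\,dW\le C\beta r^{n-1}$. Hence $|P_\ee\nabla w_r|\le C\sqrt\beta/r$, and by \eqref{eq:nondeg} we get $|a\cdot\ee|+|b\cdot\ee|\le C\sqrt\beta$. Consequently
\[
\int_{B_r(x)\times\Sp}\chi\,|a\cdot\theta|\,|b\cdot\theta|\,dW\le C\beta r^{n-1}.
\]

In the formula for $\nabla^2w_r$ we may therefore replace $a$ by $P_\theta a$, with an error $O(\beta/r^2)$. We then apply \eqref{eq:curv} to $\varphi=\rho_r(x-x')(b\cdot\theta)\chi$. The term containing $\chi'$ is $O(\beta/r^2)$, by the second part of the definition of $\beta_j$. We arrive at
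\begin{equation}\label{eq:Ar}
A_r(a,b)=\frac{\pm1}{|\nabla w_r(x)|}\int\rho_r\,\chi\,\big(A(a,b)-H\,(a\cdot\theta)(b\cdot\theta)\big)\,dW+O(\beta/r).
\end{equation}
In particular, by \eqref{eq:beta} and \eqref{eq:nondeg},
\begin{equation}\label{eq:dom}
|A_r(x)|\le Cr^{1-n}\int_{B_{3r}(x)}g\,d\mu\le C\Mx g(x')\qquad\text{for all }x'\in B_r(x).
\end{equation}

\medskip\noindent\emph{Step 4: convergence.}
For a function $f$ on $\Sigma_r$, Fubini's theorem gives
\[
\int_{\Sigma_r\setminus O}f\,d\Ha=\int J_rf\,d\mu,\qquad J_rf(x'):=\int_{\Sigma_r\setminus O}f(x)\,\frac{\rho_r(x-x')}{\rho_r*\mu(x)}\,d\Ha(x).
\]
By \eqref{eq:nondeg}, \eqref{eq:area} and \eqref{eq:dom} we have $J_r1\le C$ and $J_r(Q_p(A_r))\le C_p(\Mx g)^2$. The last function is $\mu$-integrable. By dominated convergence and \eqref{eq:badsmall}, it suffices to prove the following at every typical point $x_0$ with $\Mx g(x_0)<\infty$:
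\begin{equation}\label{eq:goal}
J_r1(x_0)\to\tfrac12,\qquad\sup_{\Sigma_r\cap B_r(x_0)}|Q_p(A_r)-Q_p(A_0)|\to0 .
\end{equation}

Consider the indices $j$ with $B^j\subset B_{5r}(x_0)$. For small $r$ they are good, since $\omega_j\le Cr\Mx g(x_0)$. By (T3) and the choice of $\ee_j$, the first term of $\beta_j$ is $o(r)$. So $B^j\cap\{|\nn\cdot\ee_j|<9/10\}$ has measure $o(r^n)$. By (T2) the second term of $\beta_j$ is then $o(r)$ as well. Thus
\begin{equation}\label{eq:betao}
\beta_j=o(r).
\end{equation}

Now rescale by $x=x_0+rz$, write $k=k(x_0)$, and pass to a subsequence along which $t_r$ and the rescaled centres $x_j$ converge. If the limit of a rescaled ball $B^j$ meets $\nn_0^\perp$, then $\ee_j\to\pm\nn_0$ along a further subsequence. By (T1) and \eqref{eq:wj}, up to additive integers each $w^j$ converges in $L^1_{\mathrm{loc}}$ of its limit ball to $\pm k\chi_{\{z\cdot\nn_0>0\}}$. With \eqref{eq:match} it follows that, in $C^1(\overline{B_1})$,
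\[
F\to\pm\cos\big(\pi k\,\hh(z\cdot\nn_0)\big),\qquad r\,\rho_r*\mu\to2k\,\hh'(z\cdot\nn_0).
\]
The function $\hh$ increases from $0$ to $1$, with $\hh'>0$ on $(-1,1)$. So the rescaled $\Sigma_r$ converges in $C^1$ to exactly $k$ hyperplanes $\{z\cdot\nn_0=z_l\}$ with $|z_l|<1$. The integral of $\rho$ over the $l$-th hyperplane is $\hh'(z_l)$. Hence
\[
J_r1(x_0)\to\sum_{l=1}^k\frac{\hh'(z_l)}{2k\,\hh'(z_l)}=\frac12 .
\]

Finally consider \eqref{eq:Ar} at points converging to the $l$-th hyperplane. The limits of $a$ and $b$ are orthogonal to $\nn_0$, and $r|\nabla w_r|\to k\hh'(z_l)$. By (T1) and (T2), $r$ times the integral tends to $\pm k\hh'(z_l)A_0(a,b)$. The error term tends to zero by \eqref{eq:betao}. Thus $A_r\to\pm A_0$.

Every subsequence has a further subsequence along which these conclusions hold. This proves \eqref{eq:goal}, and completes the proofs of Theorems~\ref{thm:approx} and~\ref{thm:main}. \qed

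\section{Discussion}\label{sec:disc}

\subsection{The elastic moduli}
In $\R^3$ the exponent $p$ changes the coefficient of $H^2$ but not that of $K$. The computation in Proposition~\ref{prop:smooth} shows why. In a curved layer, lipids at different depths are stretched by different amounts, and this variation is proportional to $\eps H$. A strictly convex cost penalizes it. Proposition~\ref{prop:p} shows that tilting the lipids cannot avoid this penalty.

\subsection{Small defects}
In $\R^3$, defects of size $\eps$, such as pores or micelles, can have energy of order one. They may therefore occur along sequences of bounded energy. Theorem~\ref{thm:approx} shows that they are never needed, since every attainable limit is reached with optimal energy through smooth closed embedded surfaces.

\subsection{Higher dimensions}
For $n\ge4$ a closed bilayer can have unbounded density. An example is a union of nested spheres that touch at one point, with radii satisfying $\sum r_i^{n-3}<\infty$. At measures of unbounded density we have proved the lower bound only. The constants in the proof of Theorem~\ref{thm:approx} depend on the number of sheets in a ball, and we have not been able to remove this dependence. For $n\ge4$ the Gamma-limit at such measures remains open.

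\end{document}
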